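\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\clust}{\mathfrak{C}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Euclidean limit of the chemical distance in\\ slightly supercritical high dimensional percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the first-order asymptotics of the chemical distance in Bernoulli percolation on $\Z^d$ as $p\downarrow p_c$. We assume $d>6$ and Hara's two-point asymptotic, which is known for $d\ge 11$. The limit shape of chemical balls in the infinite cluster, multiplied by the correlation length $L=(p-p_c)^{-1/2}$, converges to a Euclidean ball of explicit radius. This proves, in high dimensions, the conjecture that the time constant becomes isotropic at the critical point.

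More generally, we give a single formula for the distance between two connected vertices, valid at every separation much larger than $L$. It shows that the infinite cluster is a small world below the scale $L\log L$ and is Euclidean above it.

The proof computes the growth rate of chemical balls from the incipient infinite cluster, and then realizes this rate on all scales by a renormalization with no loss in the exponent.
\end{abstract}

\section{Introduction}
In Bernoulli bond percolation, each nearest-neighbor edge of $\Z^d$ is open with probability $p$, independently of the others. Above the critical probability $p_c$ the open edges form a unique infinite cluster. Its intrinsic geometry is described by the \emph{chemical distance} $D(x,y)$, the length of a shortest open path from $x$ to $y$. We write $x\lra y$ when $D(x,y)<\infty$.

For fixed $p>p_c$ this distance is asymptotically deterministic \cite{AP,GM}. There is a norm $\mu_p$ on $\R^d$, the \emph{time constant}, such that almost surely on the event that the cluster of $0$ is infinite,
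\begin{equation}\label{eq:shape}
D(0,x)/\mu_p(x)\to 1\qquad\text{as $x\to\infty$ within the cluster of $0$.}
\end{equation}
The unit ball of $\mu_p$ is the \emph{limit shape}. It is defined by subadditivity, and little is known about it explicitly. It is conjectured that the lattice is forgotten at the critical point, in the sense that the suitably normalized limit shape converges to a Euclidean ball as $p\downarrow p_c$; see \cite[Section 1.2]{GHL}.

We prove this conjecture in high dimensions. Throughout the paper we assume that $d>6$ and that the limit
\begin{equation}\label{eq:alpha}
\alpha:=\lim_{|x|\to\infty}|x|^{d-2}\,\prob_{p_c}(0\lra x)\in(0,\infty)
\end{equation}
exists, where $|\cdot|$ is the Euclidean norm. This holds for every $d\ge 11$ \cite{Hara,FH}.

\begin{maintheorem}\label{thm:shape}
Suppose $d>6$ and \eqref{eq:alpha} holds. Then
\[
\lim_{p\downarrow p_c}\ \sup_{x\neq0}\ \Big|\,\sigma\sqrt{2\gamma\,(p-p_c)}\;\frac{\mu_p(x)}{|x|}-1\Big|=0 .
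\]
In particular, $(p-p_c)^{-1/2}\{x:\mu_p(x)\le1\}$ converges in the Hausdorff metric to the Euclidean ball of radius $\sigma\sqrt{2\gamma}$. Here $\sigma^2$ is the diffusion constant of critical geodesics, defined in \eqref{eq:E1}, and
\begin{equation}\label{eq:gamma}
\gamma=\frac{2d\,\kappa A}{1-p_c}>0,\qquad A=\frac{2\pi^{d/2}\,\alpha\,\sigma^2}{\Gamma(d/2-1)} ,
\end{equation}
where $\kappa$ is the non-intersection probability \eqref{eq:kappa} of two incipient infinite clusters.
\end{maintheorem}

The radius $\sigma\sqrt{2\gamma}$ is the speed of a branching Brownian motion with variance $\sigma^2$ and growth rate $\gamma$ \cite{McK}. Branching processes are known to describe high dimensional clusters on the scale of the correlation length. The time constant, however, concerns arbitrarily large scales at a fixed $p$, where the cluster has positive density and is far from being a tree. The main work is to show that the branching description still gives the exact answer there.

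\section{Results: the metric structure of the slightly supercritical cluster}
Theorem \ref{thm:shape} takes $x\to\infty$ before $p\downarrow p_c$. It follows from a stronger statement, in which the two limits may be taken together in any way beyond the correlation length. For $p>p_c$ put $L=(p-p_c)^{-1/2}$ and
\begin{equation}\label{eq:formula}
\cD_p(x):=\frac{L^2}{2\gamma}\left((d-6)\log L+\sqrt{(d-6)^2\log^2L+\frac{2\gamma\,|x|^2}{\sigma^2L^2}}\ \right).
\end{equation}

\begin{maintheorem}\label{thm:dist}
Under the hypotheses of Theorem \ref{thm:shape}, for every $\epsilon>0$,
\[
\lim_{K\to\infty}\ \limsup_{p\downarrow p_c}\ \sup_{|x|\ge KL}\ \prob_p\Big(\Big|\frac{D(0,x)}{\cD_p(x)}-1\Big|>\epsilon\ \Big|\ 0\lra x\Big)=0 .
\]
\end{maintheorem}

When $L\ll|x|\ll L\log L$, the distance is asymptotic to $(d-6)\gamma^{-1}L^2\log L$ and does not depend on $x$ to first order. This has the form of the typical distance $\varepsilon^{-1}\log(\varepsilon^3V)$ in a barely supercritical random graph \cite{DKLP}, with $\varepsilon=\gamma(p-p_c)$ and $V=L^d$. When $|x|\gg L\log L$, the distance is asymptotic to $L|x|/(\sigma\sqrt{2\gamma})$. Thus $L\log L$ is the exact scale at which the metric becomes Euclidean.

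The constant $\gamma$ enters through the mean growth of chemical balls. Let
\[
\varphi_t(z)=(2\pi\sigma^2t)^{-d/2}e^{-|z|^2/(2\sigma^2t)} .
\]

\begin{maintheorem}\label{thm:mean}
Assume the same hypotheses. Fix $\lambda\in\R$ and $T>0$, and let $f:\R^d\to\R$ be almost everywhere continuous with $|f(z)|\le Ce^{C|z|}$. Then, as $L\to\infty$,
\[
L^{-2}\sum_{x\in\Z^d}f(x/L)\,\prob_{p_c+\lambda L^{-2}}\big(D(0,x)\le TL^2\big)\longrightarrow A\int_0^T\!\!\int_{\R^d}e^{\gamma\lambda t}\varphi_t(z)f(z)\dd z\dd t .
\]
\end{maintheorem}

\paragraph{Origin of the formula.} If Theorem \ref{thm:mean} could be used pointwise and for unbounded times, the probability that $D(0,x)\le tL^2$ would be roughly $L^{2-d}\exp(\gamma t-|x|^2/(2\sigma^2L^2t))$. The probability that $0\lra x$ is of order $L^{-4}$. These agree when $tL^2=\cD_p(x)$.

\subsection{Context and Related Work}
The closest earlier result is due to Gu, Hutchcroft and Li \cite{GHL}. For $d\ge9$ and under \eqref{eq:alpha}, they prove that $\mu_p(\mathbf e_1)$ lies between two constant multiples of $(p-p_c)^{-1/2}$. They also find the order of the diffusivity and of slab thresholds, which we do not study. Their paper records the isotropy conjecture, and predicts that many points of the infinite cluster at Euclidean distance of order $L$ are at chemical distance much larger than $L^2$. Like ours, their renormalization works at the correlation length by sprinkling and avoids local uniqueness. It operates at a large constant multiple of $L$ and gives bounds up to constants, which cannot determine the shape. We do not use their results.

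In the plane, near-critical roundness was proved for the Wulff crystal by Duminil-Copin \cite{DC} and for Bernoulli first-passage percolation below $p_c$ by Yao \cite{Yao}. Both rely on conformal invariance on the triangular lattice.

At $p_c$, Chatterjee, Chinmay, Hanson and Sosoe constructed the incipient infinite cluster (IIC) under general conditionings \cite{CCHS1}, found the limit law of the chemical distance \cite{CCHS2}, and proved convergence of distance-decorated $k$-point functions, including slightly below $p_c$ \cite{CCHS3}. Blanc-Renaudie and Hutchcroft \cite{BRH} obtained the scaling limit of the critical cluster as an embedded metric measure space. The present paper takes \cite{CCHS3} as its starting point and continues that program above $p_c$. The idea of decoupling the two sides of a pivotal edge with the IIC is taken from \cite{CCHS2,CCHS3}.

Several other ideas are borrowed. The differential equation in Section \ref{sec:mean} is a sharp form of an inequality of Aizenman and Newman \cite{AN}. Cutting a chemical ball at a well chosen level, and extending a cluster from a regular point by a short path, follow Kozma and Nachmias \cite{KN1,KN2}. Comparing a locally branching model with oriented percolation goes back to \cite{BDS,Pen}, and dynamic renormalization with sprinkling to \cite{GrM}.

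\subsection{Overview of the proof}
\paragraph{Step 1: A Riccati equation.} We differentiate the space-time Laplace transform $Z$ of the chemical ball with respect to $\lambda$. The two sides of a pivotal edge decouple into two IICs, which gives $Z'=(\gamma/A)Z^2+o(1)$. The critical result of \cite{CCHS2} supplies the initial condition, and Theorem \ref{thm:mean} follows.

\paragraph{Step 2: No faster paths.} A submultiplicative inequality extends the exponential rate in Theorem \ref{thm:mean} to all times. A first moment bound then shows that $D(0,x)\ge(1-\epsilon)\cD_p(x)$.

\paragraph{Step 3: Seeds.} We grow a chemical ball for $TL^2$ steps, and use sprinkled edges to select vertices on its boundary from which a new ball can be started. Restarting costs a constant factor, but this factor does not depend on $T$. For large $T$ it is negligible against the exponential growth, so the sharp rate survives.

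\paragraph{Step 4: Transport and gluing.} Comparison with oriented percolation carries populations of seeds from $0$ and from $x$ to the midpoint. They multiply on the way until each has slightly more than $L^{d/2-1}$ vertices. Two such sets are then connected with high probability.

\subsection{Organization of the paper}
Section \ref{sec:def} contains notation, the results we quote, and a priori bounds. Section \ref{sec:mean} proves Theorem \ref{thm:mean}. Sections \ref{sec:lower} and \ref{sec:upper} prove the two halves of Theorem \ref{thm:dist}. The lemmas used in Section \ref{sec:upper} are proved in Section \ref{sec:aux}, and the IIC lemma used in Section \ref{sec:mean} is proved in Section \ref{sec:iic}. Section \ref{sec:shape} deduces Theorem \ref{thm:shape}.

\section{Definitions and Inequalities}\label{sec:def}
Let $B(r)=[-r,r]^d\cap\Z^d$, with inner vertex boundary $\partial B(r)$. We write $D_\Omega$ for the chemical distance using only vertices of $\Omega$, and $D(S,y)=\min_{v\in S}D(v,y)$. With the parameter understood from the context, set
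\[
G_n(x)=\prob(D(0,x)\le n),\qquad H_n=\sum_xG_n(x).
\]
Constants $c,C$ depend only on $d$ unless other dependence is indicated. Statements are for large $L$, and $o(1)$ refers to $L\to\infty$ with all other parameters fixed.

\subsection{Inequalities and Estimates}
Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $h_j(x)=\langle x\rangle^{2j-d}$ for $j=1,2,3$. Since $d>6$,
\begin{equation}\label{eq:conv}
h_1*h_1\le Ch_2,\quad h_1*h_2\le Ch_3,\quad \sum_{|x|>r}h_1h_2\le Cr^{6-d},\quad (h_1e^{-|\cdot|/L})*h_j\le CL^2h_j .
\end{equation}
The first three bounds are standard. For the last, split the sum according to whether the argument of $h_j$ has norm at least $|x|/2$.

We use the Harris and BK inequalities, and write $\circ$ for disjoint occurrence. Following one path until it first meets another gives the tree bound
\begin{equation}\label{eq:tree}
\prob\big(D(v,y)\le n,\ D(v,y')\le n\big)\le\sum_aG_n(a-v)G_n(y-a)G_n(y'-a).
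\end{equation}
We also use \emph{thinning}. For $q<p$, a $q$-configuration is obtained by keeping each $p$-open edge with probability $q/p$. A given open path of length at most $n$ survives with probability at least $(q/p)^n$, and a surviving geodesic remains a geodesic.

\subsection{Critical and subcritical inputs}
The following are known when $d>6$ and \eqref{eq:alpha} holds.

\emph{The critical distance} \cite[Theorem 2]{CCHS2}; see also \cite{CCHS3}. There is $\sigma>0$ such that, given $0\lra x$, the variable $\sigma^2D(0,x)/|x|^2$ converges in law as $|x|\to\infty$ to the density proportional to $t^{-d/2}e^{-1/(2t)}$. Together with \eqref{eq:alpha}, this says that for $T>0$,
\begin{equation}\label{eq:E1}
L^{d-2}\,\prob_{p_c}\big(D(0,x)\le TL^2\big)=A\int_0^T\varphi_t(x/L)\dd t+o(1),
\end{equation}
uniformly for $x/L$ in compact subsets of $\R^d\setminus\{0\}$.

\emph{The IIC} \cite[Theorem 1.1]{CCHS1}. There is a probability measure $\nu$ such that, for each cylinder event $F$,
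\begin{equation}\label{eq:E2}
\lim_{R\to\infty}\ \sup_{Q,\Omega}\ \big|\prob_{p_c}(F\mid 0\lra Q\text{ in }\Omega)-\nu(F)\big|=0 .
\end{equation}
The supremum is over sets with $Q\cap B(R)=\varnothing$ and $\Omega\supseteq B(R)$ for which the conditioning event has positive probability.

\emph{Subcritical decay} \cite[Theorem 1.1]{HMS}. For $p_c/2\le q\le p_c$,
\begin{equation}\label{eq:E3}
\prob_q(0\lra x)\le Ch_1(x)\exp\big(-c\sqrt{p_c-q}\,|x|\big).
\end{equation}
In particular the mean cluster size at $q$ is at most $C/(p_c-q)$.

\emph{Arm bounds} \cite{KN2,KN1}. For integers $r\ge1$,
\begin{equation}\label{eq:E4}
\prob_{p_c}(0\lra\partial B(r))\le Cr^{-2},\qquad \sup_{\Omega\subseteq\Z^d}\prob_{p_c}\big(\exists y: D_\Omega(0,y)=r\big)\le Cr^{-1}.
\end{equation}

\begin{definition}
Let $e$ be a neighbor of $0$, and let $\omega,\widetilde\omega$ be two configurations. Let $\clust_r$ be the $\omega$-cluster of $0$ inside $B(r)$, and let $\cN_r$ be the event that $e$ is joined to $\partial B(r)$ by an $\widetilde\omega$-open path in $B(r)\setminus\clust_r$. These events decrease in $r$. With $\nu_e$ the translate of $\nu$ by $e$, set
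\begin{equation}\label{eq:kappa}
\kappa_r=(\nu\otimes\nu_e)(\cN_r),\qquad \kappa=\lim_{r\to\infty}\kappa_r .
\end{equation}
By symmetry $\kappa$ does not depend on $e$. It is the probability that an IIC at $e$ reaches infinity while avoiding an independent IIC at $0$.
\end{definition}

\subsection{A priori bounds}
\begin{lemma}\label{lem:apriori}
Let $p\le p_c+L^{-2}$.
\begin{enumerate}
\item[(a)] For all $M\ge1$ and $n\ge0$, $\ G_n(x)\le Ce^{C_Mn/L^2}h_1(x)e^{-M|x|/L}$.
\end{enumerate}
If also $p\ge p_c$ and $n\le TL^2$, then $H_n\le C_TL^2$ and the following hold.
\begin{enumerate}
\item[(b)] $G_n(x)\le Ch_1(x)+C_TL^{-2}h_2(x)$. Hence, for a constant $C_0=C_0(d)$, we have $G_n(x)\le C_0h_1(x)$ whenever $|x|=o(L)$.
\item[(c)] The probability that an open path of length at most $n$ joins $0$ to $\partial B(RL)$ is at most $C_T(RL)^{-2}$. The expected number of vertices joined to $0$ by an open path of length at most $n$ that leaves $B(RL)$ is at most $C_TL^2/R$.
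\item[(d)] For every $\Omega$, $\ \prob(\exists y:D_\Omega(0,y)=\lceil L^2\rceil)\le CL^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assume by monotonicity that $p=p_c+L^{-2}$, thin to $q=p_c-(M/c)^2L^{-2}$, and use \eqref{eq:E3}. For (b), Russo's formula, BK and (a) give $\partial_pG_n\le C_T\,h_1*h_1\le C_Th_2$; now integrate from $p_c$. Part (d) and the first half of (c) follow from \eqref{eq:E4} by thinning to $p_c$. For the second half of (c), thin to $q=p_c-L^{-2}$. By \eqref{eq:tree} and \eqref{eq:E3}, the size of the $q$-cluster of $0$ has second moment at most $CL^6$. By Cauchy--Schwarz its expectation on the event $0\lra\partial B(RL)$ is at most $CL^3/(RL)$.
\end{proof}

\section{Two-point function scaling}\label{sec:mean}
In this section we prove Theorem \ref{thm:mean}. By rescaling $L$ we may assume $\lambda\le1$. We fix $\Lambda\ge1$, and all estimates are uniform over $p=p_c+\lambda L^{-2}$ with $-\Lambda\le\lambda\le1$.

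\subsection{Preliminary steps}
Fix $\theta\in\R^d$ with $|\theta|\le1$ and $s\ge s_0$. Put $w(n)=e^{-sn/L^2}$ and $w(\infty)=0$, so that
\begin{equation}\label{eq:layer}
w(D)=\sum_{n\ge0}\big(w(n)-w(n+1)\big)\mathbf 1\{D\le n\}.
\end{equation}
If $s_0=s_0(d)$ is large, Lemma \ref{lem:apriori}(a) gives, for all $T\ge0$,
\begin{equation}\label{eq:tail}
\E\big[w(D(0,x));\,D(0,x)\ge TL^2\big]\le C_s\,e^{-T}h_1(x)e^{-2|x|/L}.
\end{equation}
Therefore
\[
Z_L(\lambda):=L^{-2}\sum_xe^{\theta\cdot x/L}\,\E\big[w(D(0,x))\big]
\]
is bounded. It is unchanged when $\theta$ is replaced by $-\theta$. By \eqref{eq:E1} and dominated convergence,
\begin{equation}\label{eq:init}
Z_L(0)\to A/(s-\sigma^2|\theta|^2/2).
\end{equation}

Opening an edge $\{u,v\}$ replaces $D(x,y)$ by the minimum of $D(x,y)$, $D(x,u)+1+D(v,y)$ and $D(x,v)+1+D(u,y)$. At most one of the last two is smaller than the first. Apply Russo's formula to each term of \eqref{eq:layer} and translate $u$ to the origin. All terms are nonnegative, so we obtain, in integrated form,
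\begin{equation}\label{eq:russo}
Z_L'(\lambda)=\frac{L^{-4}}{1-p}\sum_{|e|=1}\ \sum_{x,y}e^{\theta\cdot(y-x)/L}I_e(x,y),
\end{equation}
where
\[
I_e(x,y)=\E\Big[\big(w(D(x,0)+1+D(e,y))-w(D(x,y))\big)_+\Big].
\]

\begin{proposition}\label{prop:riccati}
For each $e$, $\quad L^{-4}\sum_{x,y}e^{\theta\cdot(y-x)/L}I_e(x,y)=\kappa Z_L(\lambda)^2+o(1)$.
\end{proposition}

The proof uses the following weighted form of IIC convergence, which is proved in Section \ref{sec:iic}.

\begin{lemma}\label{lem:iic}
For each cylinder event $F$, $\quad L^{-2}\sum_xe^{\theta\cdot x/L}\,\E[w(D(0,x));F]=\nu(F)Z_L(\lambda)+o(1)$.
\end{lemma}

Let $\widetilde\omega$ be an independent copy of $\omega$, with distance $\widetilde D$. Write $J=D(x,0)$ and $\widetilde J=\widetilde D(e,y)$. For a function of $(x,y)$, its \emph{total} will mean its sum against $L^{-4}e^{\theta\cdot(y-x)/L}$. Applying Lemma \ref{lem:iic} to $\omega$ and $\widetilde\omega$ separately shows that
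\begin{equation}\label{eq:Ir}
I^{(r)}(x,y):=\E\big[w(J)w(\widetilde J);\,\cN_r\big]\quad\text{has total }\ \kappa_rZ_L(\lambda)^2+o(1).
\end{equation}
We compare $I_e$ with $I^{(r)}$. Throughout, $M=|B(r)|$.

\subsection{Upper bound in Proposition \ref{prop:riccati}}
Let $J'=D(e,y)$. If $D(x,y)>J+J'+m$, then a geodesic from $e$ to $y$ avoids the ball $\cB_m=\{z:D(x,z)\le J+m\}$. Given $J$ and this ball, the edges with no endpoint in it are still independent. Hence
\begin{equation}\label{eq:offball}
\E\big[w(J+J');\,D(x,y)>J+J'+m\big]\le\E\big[w(J)\,w(\widetilde D_{\Z^d\setminus\cB_m}(e,y))\big].
\end{equation}
The case $m=0$ gives $I_e\le\E w(J)\,\E w(\widetilde J)$, so the terms with $y\in B(r)$ have total $o(1)$.

Let $y\notin B(r)$. Since $\cB_M\supseteq\clust_r$, the right side of \eqref{eq:offball} with $m=M$ is at most $I^{(r)}$. When $D(x,y)\le J+J'+M$, the integrand of $I_e$ is at most $sML^{-2}w(J+J')\mathbf 1\{D(x,y)>J+J'\}$. Therefore
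\[
I_e\le I^{(r)}+sML^{-2}\,\E w(J)\,\E w(\widetilde J).
\]
The last term has total $o(1)$. Now use \eqref{eq:Ir} and let $r\to\infty$.

\subsection{Lower bound in Proposition \ref{prop:riccati}}
Fix $T\ge1$ and $1\le r_0<r$. Let $n=\lfloor TL^2\rfloor$, $\cB=\{z:D(x,z)\le4n\}$ and $\widehat J=\widetilde D_{\Z^d\setminus\cB}(e,y)$. Reveal $\cB$ and use $\widetilde\omega$ for the edges with no endpoint in it. If $\widehat J$ is finite, then $y\notin\cB$, and so $D(x,y)>4n$. Thus
\begin{equation}\label{eq:Ilow}
I_e\ge(1-w(n))\,\E\big[w(J+1+\widehat J);\ J\le n,\ \widehat J\le2n\big].
\end{equation}

Suppose that $x,y\notin B(r)$, that $J,\widetilde J\le n$, and that $\cN_r$ occurs. We claim that $\widehat J\le\widetilde J+M$ unless one of the following holds:
\begin{enumerate}
\item[(i)] $\omega\in\{D(B(r_0),x)\le2n\}\circ\{B(r_0)\lra\partial B(r)\}$;
\item[(ii)] $\widetilde\omega\in\{D(B(r_0),y)\le n\}\circ\{B(r_0)\lra\partial B(r)\}$;
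\item[(iii)] some $z\in\cB\setminus B(r_0)$ lies on a self-avoiding $\widetilde\omega$-open path from $e$ to $y$ of length at most $2n$.
\end{enumerate}

First suppose some $z\in\cB\cap B(r_0)$ is not in $\clust_r$. Then $0$ and $z$ have disjoint open paths to $\partial B(r)$ inside $B(r)$. Follow a geodesic from $x$ to $0$ until it first meets one of them, and continue along that one to $B(r_0)$. This gives (i). So we may assume $\cB\cap B(r_0)\subseteq\clust_r$.

Let $\pi$ be a self-avoiding path witnessing $\cN_r$. Follow an $\widetilde\omega$-geodesic from $y$ to $e$ until it first meets $\pi\cup B(r_0)$. If this happens outside $\pi$, then (ii) holds. Otherwise continue along $\pi$ to $e$. The resulting path has length at most $\widetilde J+M\le 2n$. Its vertices in $B(r_0)$ lie on $\pi$, and so are not in $\cB$. Its other vertices are not in $\cB$ unless (iii) holds. This proves the claim.

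We now bound the exceptional events, intersected with $\{J,\widetilde J\le n\}$. By BK, Lemma \ref{lem:apriori}(a) and \eqref{eq:E4}, the probabilities of (i) and (ii) have total at most $C_Tr_0^{2d}(r-r_0)^{-2}+o(1)$. By \eqref{eq:tree}, the probability of (iii) is at most
\[
\sum_{z\notin B(r_0)}\sum_aG_{4n}(x-a)G_{4n}(a)G_{4n}(z-a)\,G_{2n}(z-e)G_{2n}(y-z).
\]
Its total is at most $C_T\sum_{z\notin B(r_0)}h_2(z)h_1(z)\le C_Tr_0^{6-d}$.

By \eqref{eq:tail}, restricting $I^{(r)}$ to $J,\widetilde J\le n$ and $x,y\notin B(r)$ reduces its total by at most $C_se^{-T}+o(1)$. Insert these bounds and \eqref{eq:Ir} in \eqref{eq:Ilow}. Then let $L$, $r$, $r_0$ and $T$ tend to infinity in that order. This completes the proof of Proposition \ref{prop:riccati}.\qed

\subsection{Proof of Theorem \ref{thm:mean}}
By \eqref{eq:russo} and Proposition \ref{prop:riccati},
\[
Z_L(\lambda)=Z_L(0)+\frac{\gamma}{A}\int_0^\lambda Z_L(\lambda')^2\dd\lambda'+o(1).
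\]
We may take $s_0>\gamma+\sigma^2$. Then \eqref{eq:init} and Gronwall's inequality give
\begin{equation}\label{eq:Zlim}
Z_L(\lambda)\to\frac{A}{s-\sigma^2|\theta|^2/2-\gamma\lambda}.
\end{equation}
For $\theta=0$, \eqref{eq:E3} gives $Z_L(-\Lambda)\le C/\Lambda$. Since $\Lambda$ is arbitrary and $s_0$ does not depend on it, \eqref{eq:Zlim} forces $\gamma>0$.

The quantity $Z_L(\lambda)$ is the Laplace transform of the measure $L^{-2}\sum_x\prob((D(0,x)/L^2,x/L)\in\cdot\,)$ on $[0,\infty)\times\R^d$. The limit in \eqref{eq:Zlim} is the transform of $Ae^{\gamma\lambda t}\varphi_t(z)\dd t\dd z$. As the convergence holds on an open set of $(s,\theta)$, the measures converge weakly after multiplication by $e^{-(s_0+1)t}$. Lemma \ref{lem:apriori}(a) controls the tails for test functions of exponential growth.\qed

\section{Lower bound on the distance}\label{sec:lower}
From now on $p=p_c+L^{-2}$. Write $z=x/L$ and
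\[
\Phi(t)=\gamma t-\frac{|z|^2}{2\sigma^2t}.
\]
Then $\cD_p(x)=t_*L^2$, where $t_*$ is the positive solution of $\Phi(t_*)=(d-6)\log L$. We have
\begin{equation}\label{eq:tstar}
\Phi'\ge\gamma,\qquad \gamma t_*\ge(d-6)\log L,\qquad |z|/t_*\le\sigma\sqrt{2\gamma},\qquad t_*\le C(\log L+|z|).
\end{equation}
The density of the infinite cluster is at least $c(p-p_c)$ \cite{CC}. By uniqueness of that cluster and the Harris inequality,
\begin{equation}\label{eq:conn}
\prob_p(0\lra x)\ge cL^{-4}\quad\text{for all }x .
\end{equation}

\begin{proposition}\label{prop:lower}
For $\epsilon\in(0,1/2)$, $\quad\sup_{|x|\ge L}\prob_p\big(D(0,x)\le(1-\epsilon)\cD_p(x)\big)=o(L^{-4})$.
\end{proposition}
\begin{proof}
Reveal the chemical ball of radius $j$. The part of a geodesic beyond level $j$ uses only unrevealed edges. Hence, with $G_n=0$ for $n<0$,
\begin{equation}\label{eq:submult}
G_n(x)\le G_j(x)+\sum_y\prob(D(0,y)=j)\,G_{n-j}(x-y).
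\end{equation}
Let $|\theta|\le2\sqrt{2\gamma}/\sigma$, and put
\[
\psi=\gamma+\sigma^2|\theta|^2/2,\qquad g_n(x)=e^{\theta\cdot x/L}G_n(x),\qquad H_n^\theta=\sum_xg_n(x).
\]
By Theorem \ref{thm:mean}, $H^\theta_{(T+1)L^2}\le Ce^{\psi T}L^2$ for each fixed $T$ and large $L$. This is uniform in $\theta$, because pointwise convergence of convex functions is locally uniform. Set $\beta=\gamma\epsilon/2$ and fix $T$ large. By the pigeonhole principle, some $j\in[TL^2,(T+1)L^2]$ satisfies $H^\theta_j-H^\theta_{j-1}\le e^{(\psi+\beta)T}$. Summing \eqref{eq:submult} gives $H_n^\theta\le H_j^\theta+e^{(\psi+\beta)T}H^\theta_{n-j}$. Iterating,
\begin{equation}\label{eq:alltimes}
H^\theta_n\le C_\epsilon L^2e^{(\psi+\beta)n/L^2}\quad\text{for all }n .
\end{equation}

To make this pointwise, average \eqref{eq:submult} over $1\le j\le J:=\lfloor L^2\rfloor$. With $k=g_J/J$ we get $g_n\le Jk+k*g_n$, and therefore
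\[
g_n\le J\sum_{i=1}^dk^{*i}+k^{*d}*g_n .
\]
Lemma \ref{lem:apriori}(a) gives $k\le CL^{-2}h_1e^{-|\cdot|/L}$. So $Jk^{*i}\le Ch_1$ by \eqref{eq:conv}, and Young's inequality gives $\|k^{*d}\|_\infty\le\|k\|_{d/(d-1)}^d\le CL^{-d}$. By \eqref{eq:alltimes}, for $|x|\ge L$ and $t>0$,
\[
\prob_p(D(0,x)\le tL^2)\le C_\epsilon L^{2-d}\exp\big((\psi+\beta)t-\theta\cdot z\big).
\]
Take $t=(1-\epsilon)t_*$ and $\theta=z/(\sigma^2t)$, which is allowed by \eqref{eq:tstar}. The exponent equals $\Phi(t)+\beta t$, which is at most $(d-6)\log L-\gamma\epsilon t_*/2$. The probability is thus at most $C_\epsilon L^{-4-\epsilon/2}$.
\end{proof}

\section{Upper bound on the distance}\label{sec:upper}
By \eqref{eq:conn} and Proposition \ref{prop:lower}, Theorem \ref{thm:dist} follows from the next statement.

\begin{proposition}\label{prop:upper}
For $\epsilon\in(0,1)$,
\[
\lim_{K\to\infty}\limsup_{L\to\infty}\ \sup_{|x|\ge KL}L^4\,\prob_p\big((1+2\epsilon)\cD_p(x)<D(0,x)<\infty\big)=0 .
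\]
\end{proposition}

\subsection{Explorations and seeds}\label{sec:seeds}
Fix $\eta\in(0,1/2]$ and put
\[
p'=p_c+(1-\eta)L^{-2},\qquad \gamma'=(1-\eta)\gamma,\qquad \delta=\frac{p-p'}{1-p'}\in[\eta L^{-2},CL^{-2}].
\]
Give each edge two independent bits: a \emph{base} bit, equal to one with probability $p'$, and an \emph{extra} bit, equal to one with probability $\delta$. The edge is open if either bit is one. This is percolation with parameter $p$.

We reveal bits gradually and keep a finite set $E$ of \emph{explored} vertices. Every revealed bit will belong to an edge with an endpoint in $E$. The bits of edges inside $\Z^d\setminus E$ are therefore independent of the past. Set
\[
\zeta=\frac1{100d},\qquad \ell=L^{1-\zeta},\qquad s_*=\lceil L^{d/2-1}\log L\rceil,
\]
and for vertex sets $E,S$ define
\[
U_E(v)=\sum_{y\in E,\ |y-v|\le\ell}h_1(y-v),\qquad \cE(S)=\sum_{v\ne v'\in S}h_2(v-v').
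\]
The first quantity controls the chance that a path from $v$ hits $E$. The second controls the overlap of clusters started from different points of $S$. Note that $U_E\ge1$ on $E$.

The next definition involves a small constant $a_0=a_0(d)\in(0,1)$, fixed in Section \ref{sec:aux}, and an integer $\rho$, fixed in Lemma \ref{lem:growth}.

\begin{definition}
The set $E$ is \emph{sparse} if every ball of radius $L$ contains at most $L^{d/2+5/4}$ of its points.

A vertex $v$ is \emph{$b$-free} if there is $v^*=v+j\mathbf e_1$, with $0\le j\le\rho$, such that the segment from $v$ to $v^*$ avoids $E$ and $U_E(v^*)\le b$.

A set $S$ is a \emph{seed set} if $L^2\le|S|\le s_*$, $\ \cE(S)\le L^{-\zeta}|S|$, and at least half of its vertices are $2a_0$-free. It is \emph{fresh} if all its vertices are $a_0$-free.
\end{definition}

The \emph{damage} done to $S$ by a set $E'$ is $\sum_{v\in S}\sum_{j=0}^\rho U_{E'}(v+j\mathbf e_1)$. By Markov's inequality, a fresh seed set remains a seed set as long as the vertices later added to $E$ do total damage at most $a_0|S|/2$.

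\paragraph{One step.} A step starts from a seed set $S$ and has parameters $T$ and $R$. It may also be given a family of at most $\log^2L$ \emph{protected} sets, each at distance at least $L$ from $S$. Let $S_0$ be the set of $2a_0$-free vertices of $S$, and let $\Omega$ be the set of vertices within distance $RL$ of $S$.
\begin{enumerate}
\item Run a breadth-first search from $S_0$ along base-open edges of $\Omega\setminus E$, up to depth $n=\lfloor TL^2\rfloor$. To \emph{process} a vertex is to reveal the base bits of its edges in $\Omega\setminus E$. Let $\cB$ be the set of processed vertices.
\item \emph{Abort} if processing the next vertex would make $|\cB|>|S|L^2\log L$, or would make the damage done by $\cB$ to a protected set $S^\circ$ exceed $L^{-1/4}|S^\circ|$.
\item Suppose the search is not aborted. Call $y\in\cB$ \emph{good} if the segment from $y$ to $y+\rho\mathbf e_1$ avoids $E$ and $U_{E\cup\cB}(y+\rho\mathbf e_1)\le a_0$. For good $y$, let $u$ be the last vertex of $\cB$ on this segment, and call $u+\mathbf e_1$ a \emph{candidate}. Reveal the extra bit of the edge $\{u,u+\mathbf e_1\}$. Let $S'$ be the set of candidates for which this bit is one.
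\item In either case, replace $E$ by $E\cup\cB$.
\end{enumerate}
Every vertex of $S'$ is $a_0$-free for the new explored set, and is within chemical distance $n+1$ of $S$. Each candidate arises from at most $\rho$ good vertices. Given $\cB$, the candidates belong to $S'$ independently with probability $\delta$.

\subsection{Three lemmas}
For $W\subseteq\R^d$ write $\cM_T(W)=A\int_0^T\int_We^{\gamma't}\varphi_t(z)\dd z\dd t$. In the first lemma, the essential point is that $c_1$ does not depend on $T$.

\begin{lemma}[Growth]\label{lem:growth}
For $\beta\in(0,1)$ there are $\rho$, $c_1\in(0,1)$ and $C_1$, depending only on $d$ and $\beta$, with the following property. For every $\eta$ and $T\ge1$ there is $R$ such that the following holds for large $L$. Let $E$ be sparse, $S$ a seed set, $W$ a Euclidean ball and $m\ge1$. Assume that
\[
\cM_T(W-v/L)\ge m\ \text{ for all }v\in S,\qquad |S|\ge C_1e^{2\gamma'T}m^{-2}L^2 .
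\]
Then, with conditional probability at least $1-\beta$, the step is not aborted, $\cE(S')\le L^{-\zeta}|S|$, and at least $c_1\eta m|S|$ vertices of $S'$ lie within distance $\rho$ of $LW$.
\end{lemma}

\begin{lemma}[Start]\label{lem:start}
Fix $\beta,\rho,\eta$ as above and $N_0\ge1$. There are $N\ge N_0$ and $R_0$ such that, for large $L$, there is an exploration confined to $B(R_0L)$ which explores at most $L^4\log^2L$ vertices and has the following properties. On an event $\mathcal S$ determined by it, it produces a fresh seed set of size $\lceil NL^2\rceil$, contained in a ball of radius $L$ and within chemical distance $R_0L^2$ of $0$. With $\mathcal H=\{0\lra\partial B(R_0L)\}$ and $C=C(d)$,
\[
\prob(\mathcal S)\le CL^{-2},\qquad \prob(\mathcal H)\le CL^{-2},\qquad \prob(\mathcal H\setminus\mathcal S)\le C\beta L^{-2}.
\]
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $E$ be sparse. Let $S_1,S_2$ be seed sets of size $s_*$, contained in balls of radius $2L$ whose centers are $10L$ apart. With conditional probability $1-o(1)$, some open path of length at most $2L^2$ joins $S_1$ to $S_2$.
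\end{lemma}

\subsection{Proof of Proposition \ref{prop:upper}}
\paragraph{Parameters.} Fix a small $\beta>0$, and take $\rho,c_1,C_1$ from Lemma \ref{lem:growth}. Put $\eta=\epsilon/8$, $t=(1+\epsilon)t_*$ and $u=|z|/t$. By \eqref{eq:tstar}, $u$ is bounded and
\[
\gamma'-\frac{u^2}{2\sigma^2}=\frac{\Phi(t)}t-\frac{\gamma\epsilon}8\ge\frac{(d-6)\log L}{t}+\frac{3\gamma\epsilon}8 .
\]
For $T\ge2$, consider a unit ball all of whose points are within distance $uT+14$ of the origin. Integrating over times in $[T-1,T]$ shows that its $\cM_T$-mass is at least
\[
m:=cT^{-d/2}\exp\big((\gamma'-u^2/(2\sigma^2))T\big).
\]
We may therefore fix $T$, depending only on $d,\epsilon,\beta$, so that
\begin{equation}\label{eq:factor}
c_1\eta m\ge\Theta:=\exp\Big(\frac{T(d-6)\log L}{t}+\frac{\gamma\epsilon T}4\Big)>1 .
\end{equation}
Take $R$ from Lemma \ref{lem:growth}. Take $N$ and $R_0$ from Lemma \ref{lem:start} with $N_0=\max\{1,C_1e^{2\gamma'T}\}$. Finally let $|x|\ge KL$, with $K$ much larger than $R_0$.

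\paragraph{Starting.} Run the exploration of Lemma \ref{lem:start} at $0$ and at $x$. The two explorations take place in distant boxes, so they are independent and do no damage to each other's seeds. The event $0\lra x$ implies both arm events $\mathcal H$. Hence the probability that $0\lra x$ and one of the explorations fails is at most $C\beta L^{-4}$. Both succeed with probability at most $CL^{-4}$.

It now suffices to prove the following. Given two successful explorations, $D(0,x)\le(1+2\epsilon)\cD_p(x)$ with conditional probability at least $1-\beta'-o(1)$, where $\beta'\to0$ as $\beta\to0$.

\paragraph{Two oriented lattices.} Let the two seed sets lie in balls of radius $L$ centered at $Ly_1$ and $Ly_2$. Choose orthonormal vectors $e',e''$ and a vector $\mathbf w$ orthogonal to both, such that $y_2-y_1=\mathbf w+10e''$. Then $|\mathbf w|=|z|+O(R_0+1)$. Let $k$ be the least even integer with $k\ge t/(2T)$. For $0\le i\le k$ and $|j|\le i$ with $i+j$ even, define the \emph{forward} and \emph{backward sites}
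\[
y_1+\frac{i}{2k}\mathbf w+10je',\qquad y_2-\frac{i}{2k}\mathbf w+10je' .
\]
The two families lie in parallel planes at distance $10$, and their two sites labelled $(k,0)$ are exactly $10$ apart. Within a family, the sites $(i,j)$ and $(i+1,j\pm1)$ are at distance at most $uT+11$ for large $L$.

Set $s_0=\lceil NL^2\rceil$ and $s_{i+1}=\min\{\lceil\Theta s_i\rceil,s_*\}$. By \eqref{eq:factor} and \eqref{eq:tstar},
\[
L^2\Theta^k\ge L^{d/2-1}e^{\gamma\epsilon t/8}\ge s_*,
\]
so $s_k=s_*$. A site $y$ in layer $i$ will be called \emph{occupied} once it has been given a fresh seed set of size $s_i$ within distance $2L$ of $Ly$. Initially the two sites $(0,0)$ are occupied.

\paragraph{The process.} Visit the occupied forward sites with $i<k$ one at a time, in order of increasing $i$. At each, perform one step from its seed set. Call the step \emph{successful} if the conclusion of Lemma \ref{lem:growth} holds for both unit balls centered at $(i+1,j\pm1)$. In that case, give each of these two sites, if it is not yet occupied, a subset of $S'$ of size $s_{i+1}$. This is possible by \eqref{eq:factor}, and the subset is a fresh seed set because $s_{i+1}\ge s_i$.

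When the forward process ends, discard its remaining seed sets except the one at $(k,0)$. Then do the same on the backward lattice. During each step, protect all other seed sets that are still waiting to be used and are near enough to be damaged. They belong to sites with a different value of $j$ or to the other plane, so they are at distance at least $L$ from the active set.

We check that the hypotheses of Lemma \ref{lem:growth} hold at every step, whatever happened earlier. The number of sites within a fixed distance of any point is $O(\log L)$. Indeed, by \eqref{eq:tstar}, either $|z|\le\log L$ and $k=O(\log L)$, or the spacing $|\mathbf w|/(2k)$ is bounded below. So each ball of radius $L$, and each seed set, is affected by $O(\log L)$ steps, and each step has $O(\log L)$ sets to protect. By the abort rule, a ball of radius $L$ contains $O(s_*L^2\log^2L)$ explored vertices, so $E$ stays sparse. A waiting set $S^\circ$ suffers total damage $O(L^{-1/4}\log L)|S^\circ|$, so it remains a seed set. The size condition holds by the choice of $N_0$.

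Each step is therefore successful with conditional probability at least $1-2\beta$. Thus the occupied sites of each lattice dominate the cluster of the origin in oriented site percolation of density $1-2\beta$.

In that model $(k,0)$ is reached with probability tending to one as $\beta\to0$, uniformly in even $k$. This is the usual contour argument \cite{Dur}: otherwise a dual path separates two opposite corners of a square, there are at most $Cj3^j$ such paths of length $j$, and each requires at least $j/4$ closed sites.

\paragraph{Conclusion.} Suppose both sites $(k,0)$ are occupied. By Lemma \ref{lem:glue}, with conditional probability $1-o(1)$,
\[
D(0,x)\le2R_0L^2+2k(TL^2+1)+2L^2=(1+o(1))\,tL^2\le(1+2\epsilon)\cD_p(x).
\]
All estimates are uniform in $x$. Letting $\beta\to0$ proves Proposition \ref{prop:upper}, and with it Theorem \ref{thm:dist}.\qed

\section{Auxiliary Lemmas}\label{sec:aux}
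\subsection{Breadth-first search}
Consider a breadth-first search from a set $S_0$, to depth at most $n\le TL^2$, on a subgraph $\Omega'$ of $\Z^d$ with parameter in $[p_c,p]$. The search may be stopped by any rule. Its set $\cB$ of processed vertices is a forest rooted at $S_0$.

Two vertices with different roots are reached by disjoint paths. Two vertices with the same root have a last common ancestor $a$. They are reached from $a$ by edge-disjoint paths that were unrevealed just before $a$ was processed. By BK, for any $F\ge0$,
\begin{equation}\label{eq:pairs}
\begin{split}
\E\sum_{y,y'\in\cB}F(y,y')\le{}&\sum_{v\ne v'\in S_0}\sum_{y,y'}G_n(y-v)G_n(y'-v')F(y,y')\\
&+\sum_a\prob(a\in\cB)\sum_{y,y'}G_n(y-a)G_n(y'-a)F(y,y').
\end{split}
\end{equation}

Now let the search run to depth $n$ without stopping, and put $Y=|\cB\cap V|$ for a vertex set $V$. The increasing events $\{y\in\cB\}$ and $\{y'\in\cB\}$ occur disjointly when the roots differ. The same reasoning therefore gives
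\begin{equation}\label{eq:var}
\operatorname{Var}Y\le\E\sum_{a\in\cB}\Big(\sum_{y\in V}G_{n-\operatorname{depth}(a)}(y-a)\Big)^2 .
\end{equation}
By inclusion-exclusion and \eqref{eq:tree},
\begin{equation}\label{eq:bonf}
\E Y\ge\sum_{v\in S_0}\sum_{y\in V}\prob(D_{\Omega'}(v,y)\le n)-\sum_{v\ne v'\in S_0}\sum_a\sum_{y\in V}G_n(a-v)G_n(a-v')G_n(y-a).
\end{equation}

\begin{lemma}\label{lem:energy}
Suppose $|S_0|\le s_*$ and $\cE(S_0)\le|S_0|$. Let $V^+$ be the $\ell$-neighborhood of $V$. For any stopping rule, with $C=C(d)$,
\begin{align}
\E\sum_{y\in\cB\cap V}U_\cB(y+\rho\mathbf e_1)&\le C\rho^{6-d}\,\E|\cB\cap V^+|+o(|S_0|L^2),\label{eq:en1}\\
\E\,\cE(\cB)&\le C_T|S_0|L^{4-2\zeta}.\label{eq:en2}
\end{align}
\end{lemma}
\begin{proof}
We have $h_3\le C(\ell^2h_2+\ell^{6-d})$ and $s_*\ell^{6-d}\le\ell^2$. Hence
\begin{equation}\label{eq:h3}
\sum_{v\ne v'\in S_0}h_3(v-v')\le C\ell^2|S_0| .
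\end{equation}
For \eqref{eq:en1}, apply \eqref{eq:pairs} with $F(y,y')=\mathbf 1_{V}(y)\,h_1(y+\rho\mathbf e_1-y')$. By \eqref{eq:conv} and \eqref{eq:h3}, the first sum is $O(\ell^2|S_0|)$. In the second sum, the terms with $|y-a|\le\ell$ and $|y'-a|\le\ell$ have $a\in V^+$. By Lemma \ref{lem:apriori}(b), for each such $a$ they contribute at most
\[
C_0^2\,(h_1*h_1*h_1)(\rho\mathbf e_1)\le C\rho^{6-d}.
\]
The remaining terms contribute $O(\ell^{6-d})$ for each $a$, and $\E|\cB|\le C_T|S_0|L^2$.

For \eqref{eq:en2}, take $F(y,y')=h_2(y-y')$. Since $G_n*h_2*G_n\le C_TL^2h_3$, the first sum is at most $C_TL^2\ell^2|S_0|$. The second is at most $C_T\E|\cB|\sum_yh_2(y)^2e^{-|y|/L}$. As $d\ge7$, this is at most $C_T|S_0|L^3$.
\end{proof}

We also note that for sparse $E$, any vertex $v$ and $j=1,2$,
\begin{equation}\label{eq:sparse}
\sum_{y\in E,\ |y-v|>\ell}h_j(y-v)e^{-|y-v|/L}\le CL^{d/2+5/4}\ell^{2j-d}=o(L^{2j-2}).
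\end{equation}

\subsection{Proof of Lemma \ref{lem:growth}}
We require $a_0\le1/(16C_0)$. Here $G_n$ and $H_n$ refer to the parameter $p'$. We analyze the search without the abort rule, and show at the end that an abort is unlikely. Let $V=LW\cap\Z^d$ and $Y=|\cB\cap V|$.

The limit measure $\cM_T$ in Theorem \ref{thm:mean} is finite and absolutely continuous. So the convergence there is uniform over indicators of Euclidean balls \cite{RR}. Moving a ball or changing its radius by $o(1)$, or changing $T$ by $o(1)$, changes the limit by $o(1)$, again uniformly.

\paragraph{The mean.} Let $v\in S_0$, with $v^*$ as in the definition of a free vertex, and put $m_v=\cM_T(W-v/L)\ge m$. The expected number of $y\in V$ with $D(v^*,y)\le n-\rho$ is $(m_v+o(1))L^2$. By Lemma \ref{lem:apriori}(c), we can choose $R$ so that paths leaving $\Omega$ account for at most $L^2/8$ of this. By BK, Lemma \ref{lem:apriori}(b) and \eqref{eq:sparse}, paths meeting $E$ account for at most
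\[
\sum_{y'\in E}G_n(y'-v^*)\sum_{y\in V}G_n(y-y')\le C_0U_E(v^*)(m_v+o(1))L^2+o(L^2)\le\big(\tfrac14m_v+o(1)\big)L^2 .
\]
So at least $mL^2/2$ remains. By the Harris inequality, opening the segment from $v$ to $v^*$ costs at most a factor $p_c^\rho$. The last sum in \eqref{eq:bonf} is at most $C_TL^2\cE(S)=o(|S|L^2)$. Since $|S_0|\ge|S|/2$,
\begin{equation}\label{eq:EY}
\E Y\ge\tfrac15\,p_c^\rho\,m|S|L^2 .
\end{equation}

\paragraph{The variance.} The depth of $a$ is at least $D(S_0,a)$. By \eqref{eq:var} and Theorem \ref{thm:mean},
\[
\operatorname{Var}Y\le|S|\sum_a\E\big[H_{n-D(0,a)}^2\big]\le C|S|L^6\int_0^Te^{\gamma't}e^{2\gamma'(T-t)}\dd t\le C|S|L^6e^{2\gamma'T},
\]
where $C$ depends only on $d$. Thus $\prob(Y<\E Y/2)\le\beta/3$ if $C_1$ is large in terms of $\rho$ and $\beta$.

\paragraph{Good vertices.} If $y\in\cB\cap V$ is not good, then
\[
U_\cB(y+\rho\mathbf e_1)>a_0/2\qquad\text{or}\qquad\sum_{j=0}^\rho U_E(y+j\mathbf e_1)>a_0/2 .
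\]
We have $\E|\cB\cap(V^+\setminus V)|=o(|S|L^2)$. So \eqref{eq:en1} bounds the expected number of vertices of the first kind by $Ca_0^{-1}\rho^{6-d}\,\E Y+o(|S|L^2)$. By \eqref{eq:conv} and \eqref{eq:sparse}, the expected number of the second kind is at most
\[
C_{T,\rho}\sum_{v\in S_0}\sum_{y\in E}h_2(y-v^*)e^{-|y-v^*|/L}\le C_{T,\rho}\sum_{v\in S_0}\big(\ell^2U_E(v^*)+o(L^2)\big)=o(|S|L^2).
\]
We now fix $\rho$ so that $Ca_0^{-1}\rho^{6-d}\le\beta/20$. This choice depends only on $d$ and $\beta$. By Markov's inequality, with probability at least $1-\beta/3$ at most $\E Y/4$ vertices of $\cB\cap V$ fail to be good.

On these two events there are at least $\E Y/(4\rho)$ candidates within distance $\rho$ of $V$. With conditional probability $1-o(1)$, at least $\delta\,\E Y/(8\rho)$ of them lie in $S'$. By \eqref{eq:EY}, this is at least $c_1\eta m|S|$ with $c_1=p_c^\rho/(40\rho)$.

\paragraph{Remaining conditions.} Candidates are translates by $\mathbf e_1$ of vertices of $\cB$. By \eqref{eq:en2},
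\[
\E\,\cE(S')\le\delta^2\,\E\,\cE(\cB)\le C_T|S|L^{-2\zeta}.
\]
So $\cE(S')\le L^{-\zeta}|S|$ with probability $1-o(1)$. Next, $\E|\cB|\le C_T|S|L^2$. Finally, the expected damage to a protected set $S^\circ$ is at most
\[
C_{T,\rho}\sum_{v\in S}\sum_{v'\in S^\circ}h_2(v-v')\le C_{T,\rho}\,s_*L^{4-d}|S^\circ|\le C_{T,\rho}L^{-1/2}(\log L)\,|S^\circ| .
\]
By Markov's inequality and a union bound, the step is aborted with probability $o(1)$.\qed

\subsection{Proof of Lemma \ref{lem:start}}
The exploration has two stages. The first produces a seed set which may be spread over a large region. The second concentrates it in a ball of radius $L$.

There is $c_2=c_2(d)>0$ such that, for $T'\ge1$, the ball of radius $T'$ centered at the origin has $\cM_{T'}$-mass at least $c_2e^{\gamma'T'}$. Put
\[
N_1=\max\{1,C_1c_2^{-2}\},\qquad N=\max\{N_0,N_1\},\qquad M=16\rho N_1/\beta .
\]
Let $K_1\ge\max\{8,\beta/\eta\}$ be a large integer, chosen below in terms of $M$ and $\beta$, and set
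\[
r=\lceil L^2\rceil,\qquad n=K_1r,\qquad k=\lceil MK_1L^4/4\rceil .
\]

\paragraph{First stage.} Here we use a smaller sprinkling $\delta_0=\beta K_1^{-1}L^{-2}\le\delta$. To arrange this, write each extra bit as the maximum of two independent bits, one of which has mean $\delta_0$. In this stage only, the other one is counted as part of the base bit. The base parameter is then some $p''\in[p',p]$ with $p-p''\le\delta_0$.

Run a breadth-first search from $0$ along base-open edges, to depth $n$, and stop when $k$ vertices have been processed. By Lemma \ref{lem:apriori}(c), we can choose $R_1$ so that an open path of length at most $n$ reaches $\partial B(R_1L)$ with probability at most $\beta L^{-2}$. If the search is about to process a vertex of $\partial B(R_1L)$, we declare failure. In the estimates below we ignore this rule and account for it by this exceptional event.

Outside the exceptional event, $0\lra\partial B(R_1L)$ implies that some vertex is at chemical distance exactly $n$ from $0$. This has probability at most $CL^{-2}$ by Lemma \ref{lem:apriori}(d), which proves the bound on $\prob(\mathcal H)$ for any $R_0\ge R_1$. Given the open edges, a chosen geodesic of length $n$ is base-open with probability $(p''/p)^n\ge1-C\beta$. So, at a total cost of $C\beta L^{-2}$, we may assume that level $n$ of the base cluster is nonempty.

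We next show that the search then processes $k$ vertices, except with probability $C\beta L^{-2}$. Call a level \emph{thin} if it has at most $ML^2$ vertices. Suppose the base cluster has been revealed up to a thin level $j$. Reveal in turn the clusters of the vertices of this level, each in the graph that remains. By Lemma \ref{lem:apriori}(d), all of them have chemical radius less than $r$ with probability at least $(1-CL^{-2})^{ML^2}\ge c_M>0$. In that case level $j+r$ is empty.

Divide the levels $1,\dots,n$ into $K_1$ blocks of length $r$. If they contain fewer than $k$ vertices, then at least $3K_1/4$ blocks contain a thin level. Let $j_1$ be the first thin level with $j_1\ge r$, and $j_{i+1}$ the first with $j_{i+1}\ge j_i+r$. At least $K_1/4$ of these stopping times are at most $n$. The probability that this happens and level $n$ is nonempty is at most $CL^{-2}(1-c_M)^{K_1/4-1}$. We choose $K_1$ so that this is at most $C\beta L^{-2}$.

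By Lemma \ref{lem:apriori}(d), $\E|\cB|\le H_r+CkL^{-2}\le CkL^{-2}$. In particular,
\begin{equation}\label{eq:reachk}
\prob(|\cB|=k)\le CL^{-2}.
\end{equation}
Define good vertices and candidates as in Section \ref{sec:seeds}, with $E=\varnothing$. By \eqref{eq:en1} and the choice of $\rho$, the probability that more than $k/2$ vertices fail to be good is at most $C\beta L^{-2}$.

Otherwise, on $\{|\cB|=k\}$, there are at least $k/(2\rho)$ candidates. Each is retained with probability $\delta_0$, and $\delta_0k/(2\rho)\ge2N_1L^2$. So at least $N_1L^2$ are retained, with conditional probability $1-o(1)$. By \eqref{eq:en2} and Markov's inequality, the retained set has $\cE>L^{2-\zeta}$ with probability $O(L^{-2-\zeta})$. Outside these events we obtain a fresh seed set $S$ of size $\lceil N_1L^2\rceil$.

\paragraph{Second stage.} Perform one step from $S$, with time parameter $T'$. Apply Lemma \ref{lem:growth} to the ball $W$ of radius $dR_1+T'$ centered at the origin, with $m=c_2e^{\gamma'T'}$. Its size hypothesis holds for every $T'$, by the choice of $N_1$.

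With conditional probability at least $1-\beta$, we get at least $c_1\eta c_2e^{\gamma'T'}L^2$ vertices of $S'$ within distance $\rho$ of $LW$. That region is covered by $C(R_1+T')^d$ balls of radius $L$. For $T'$ large, one of these balls contains $\lceil NL^2\rceil$ vertices of $S'$. They form a fresh seed set, since $N\ge N_1$.

Let $\mathcal S$ be the event that both stages succeed. By \eqref{eq:reachk}, $\prob(\mathcal S)\le CL^{-2}$, and failure in the second stage has probability at most $C\beta L^{-2}$. The two stages explore $O(L^4\log L)$ vertices. It remains to take $R_0$ large enough to bound the region explored and the chemical distances.\qed

\subsection{Proof of Lemma \ref{lem:glue}}
We use the full parameter $p$ on $\Z^d\setminus E$, and put $n=\lfloor L^2\rfloor+2\rho$. Let $v\in S_1$ and $v'\in S_2$ be $2a_0$-free. By \eqref{eq:E1} and monotonicity,
\[
G_{n-2\rho}(v^*-v'^*)\ge c_0L^{2-d},\qquad c_0=c_0(d)>0 .
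\]
Every vertex is at distance at least $2L$ from one of $v^*,v'^*$. By BK and \eqref{eq:sparse}, paths meeting $E$ account for at most
\[
CL^{2-d}\sum_{y\in E}\big(G_n(y-v^*)+G_n(y-v'^*)\big)\le CL^{2-d}(a_0+o(1)).
\]
We fix $a_0=a_0(d)\le1/(16C_0)$ so small that this is at most $c_0L^{2-d}/2$. By the Harris inequality,
\[
\prob(D_{\Z^d\setminus E}(v,v')\le n)\ge c_\rho L^{2-d}.
\]

Run a breadth-first search to depth $n$ from the free vertices of $S_1$, and let $Y$ be the number of vertices of $S_2$ it reaches. Put
\[
f_i(a)=\sum_{v\in S_i}G_n(a-v),\qquad X=s_*^2L^{2-d}\ge\log^2L .
\]
Then $\sum_af_i\le Cs_*L^2$ and $\sum_af_i^2\le C(s_*+\cE(S_i))\le Cs_*$. Each vertex $a$ is at distance at least $L$ from $S_i$ for some $i\in\{1,2\}$, and then $f_i(a)\le Cs_*L^{2-d}$. Splitting according to this alternative, the last sum in \eqref{eq:bonf} is at most
\[
Cs_*L^{2-d}\cE(S_1)+C(s_*L^{2-d})^2s_*L^2\le CX\big(L^{-\zeta}+s_*L^{4-d}\big)=o(X).
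\]
Hence $\E Y\ge c_\rho X/5$. In the same way, \eqref{eq:var} gives
\[
\operatorname{Var}Y\le\sum_af_1(a)f_2(a)^2\le CX\big(1+s_*L^{4-d}\big)\le CX .
\]
By Chebyshev's inequality, $\prob(Y=0)\le C_\rho/X\to0$.\qed

\section{Extension of IIC convergence}\label{sec:iic}
\begin{proof}[Proof of Lemma \ref{lem:iic}]
Let $\beta>0$. Choose $R$ so that $F$ depends only on edges in $B(R-1)$, and so that the supremum in \eqref{eq:E2} at radius $R-1$ is at most $\beta$. Let $R'>R$ and $M=|B(R')|$. The terms with $x\in B(R')$ are negligible, so let $x\notin B(R')$.

Let $Y_n$ be the set of vertices joined to $x$ by an open path of length at most $n$ that avoids $B(R)$. Let $Q_n$ be the set of vertices of $B(R)$ joined to $Y_n$ by an open edge. Define
\[
\mathcal A_n=\{0\lra Q_n\text{ in }B(R')\setminus Y_n\}.
\]
Given $(Y_n,Q_n)$, the edges inside $B(R')\setminus Y_n$ are independent, and their law is within $o(1)$ of the critical law in total variation. So \eqref{eq:E2} gives
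\begin{equation}\label{eq:An}
\big|\prob(F\cap\mathcal A_n)-\nu(F)\prob(\mathcal A_n)\big|\le\beta\,\prob(\mathcal A_n)+o(1)\,\prob(Q_n\ne\varnothing).
\end{equation}

We compare $\mathcal A_n$ with $\{D(0,x)\le n\}$. Clearly $\mathcal A_n$ implies $D(0,x)\le n+M$. Conversely, suppose $D(0,x)\le n$, so that $Q_n\ne\varnothing$. Follow a geodesic from $0$ until just before its first vertex in $Y_n$. There are three possibilities.
\begin{itemize}
\item This path reaches $\partial B(R')$. Then $0\lra\partial B(R')$ in $B(R')\setminus Y_n$.
\item It does not reach $\partial B(R')$, and it ends in $B(R)$. Then $\mathcal A_n$ occurs.
\item It does not reach $\partial B(R')$, and it ends outside $B(R)$. Then its next vertex lies in $B(R')\cap(Y_n\setminus Y_{n-1})$, since otherwise its last vertex would belong to $Y_n$.
\end{itemize}
By \eqref{eq:E4}, the symmetric difference of $\mathcal A_n$ and $\{D(0,x)\le n\}$ therefore has probability at most
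\begin{equation}\label{eq:symdiff}
\prob(n<D(0,x)\le n+M)+\sum_{y\in B(R')}\prob(y\in Y_n\setminus Y_{n-1})+\big(CR'^{-2}+o(1)\big)\prob(Q_n\ne\varnothing).
\end{equation}

Multiply \eqref{eq:An} and \eqref{eq:symdiff} by $L^{-2}e^{\theta\cdot x/L}(w(n)-w(n+1))$, and sum over $n$ and $x$. We have $w(n)-w(n+1)\le sL^{-2}w(n)$. The first event in \eqref{eq:symdiff} occurs for at most $M$ values of $n$. For each $y$, the second occurs for at most one $n$, and that $n$ is at least $D(x,y)$. By \eqref{eq:tail}, these two terms contribute $O(ML^{-2})$.

For the other terms, use
\[
\prob(\mathcal A_n)\le G_{n+M}(x),\qquad \prob(Q_n\ne\varnothing)\le\sum_{y\in B(R)}G_{n+1}(x-y).
\]
By \eqref{eq:layer}, the error in Lemma \ref{lem:iic} is then at most $C_s(\beta+R^dR'^{-2})+o(1)$. Let $L\to\infty$, then $R'\to\infty$, and finally $\beta\to0$.
\end{proof}

\section{The limit shape}\label{sec:shape}
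\begin{proof}[Proof of Theorem \ref{thm:shape}]
Fix $\epsilon\in(0,1)$. By Theorem \ref{thm:dist}, there is $K$ such that, for all $p>p_c$ close enough to $p_c$ and all $|x|\ge KL$,
\[
\prob_p\big(|D(0,x)/\cD_p(x)-1|\le\epsilon\ \big|\ 0\lra x\big)\ge\tfrac12 .
\]
Fix such a $p$ and let $|x|\to\infty$. The probability that $x$ lies in a finite cluster containing $0$ tends to zero. So \eqref{eq:shape} and \eqref{eq:conn} show that $D(0,x)/\mu_p(x)\to1$ in probability given $0\lra x$. By \eqref{eq:formula}, $\cD_p(x)\sim L|x|/(\sigma\sqrt{2\gamma})$. Hence
\[
\limsup_{|x|\to\infty,\ x\in\Z^d}\Big|\frac{\sigma\sqrt{2\gamma}\,\mu_p(x)}{L|x|}-1\Big|\le\epsilon .
\]
Since $\mu_p$ is homogeneous and continuous, the same bound holds at every nonzero $x\in\R^d$.
\end{proof}

\end{document}
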